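\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\conv}{\operatorname{conv}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Convex functions with bounded Monge--Amp\`ere determinant]
{On the regularity of convex functions with bounded Monge--Amp\`ere
determinant on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

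A convex function in the plane whose Monge--Amp\`ere determinant lies
between two positive constants is strictly convex and continuously
differentiable. This theorem of Aleksandrov has grown into a theory in
which nothing is assumed about the determinant except those two
bounds. Caffarelli \cite{C1,C2} proved that strictly convex solutions
are $C^{1,\alpha}$ in every dimension. Their sections have the
engulfing property \cite{GH}, and their second derivatives belong to
$L^{1+\e}$ \cite{DF,DFS,Sch}. All these results depend on one fact: at
every point and every scale, an affine change of variables turns the
solution into a function of unit size on a ball of unit size, with the
same bounds on the determinant.

On the Heisenberg group, convex functions were introduced in
\cite{DGN,LMS}. They are the functions whose symmetrized horizontal
Hessian $\cH(u)$ is nonnegative. Guti\'errez and Montanari
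\cite{GM1,GM2} attached a Monge--Amp\`ere measure to them and proved
that $\p_tu\in L^2_{loc}$. They deduced that all second order
horizontal derivatives are Radon measures. Measures of this kind were
studied further in \cite{GT,TZ}, comparison principles and the
Dirichlet problem for $\det\cH(u)=f$ in \cite{BM}, and the horizontal
normal mapping in \cite{BCK}. Calogero and Pini \cite{CP} took an
engulfing property as a hypothesis and derived consequences from it. To
our knowledge, the question of whether bounds on $\det\cH(u)$ give any
of the conclusions of Caffarelli's theory has remained open.

The purpose of this paper is to show that in $\HH^1$ they do. Let $u$
be a viscosity solution of
\begin{equation}\label{eq:main}
1\le \det\cH(u)\le\Lambda^2\qquad\text{in }\Omega\subset\HH^1 .
\end{equation}
We prove in Theorem \ref{thm:reg} that $u$ is strictly convex on
horizontal lines with a power modulus, that its horizontal gradient is
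H\"older continuous, and that all its second order horizontal
derivatives are functions in $L^{1+\e}_{loc}$. In the vertical
direction $u$ belongs to the Zygmund class, and it need not be
Lipschitz. No continuity of the determinant, smallness of $\Lambda-1$,
boundary condition or bound on $\p_tu$ is assumed. The corresponding
statement is false in $\HH^n$ for $n\ge2$.

The main step is the oscillation estimate in Theorem \ref{thm:osc}. It
says that every point is the center of a box of any small area $a$ on
which $u$ differs from an affine function by at most $Ca$. These boxes
replace the sections, and they have the engulfing property. The
Euclidean proof is not available for two reasons. The restriction of
$u$ to a horizontal plane is not convex. Also, $\p_tu$ is unchanged by
the rescalings that preserve the equation, so functions such as $|t|$,
whose determinant vanishes, are possible blow-up limits.

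We argue by contradiction and maximize an averaged vertical second
difference. In the spirit of Bernstein's method, we add to it small
multiples of the squares of two bounded vertical averages. At the
maximum point, $u$ lies above a subsolution plus a term that is
strictly convex across a plane. The first square shows that the blow-up
has a corner in the vertical variable. Because of this corner, the
second square can be made as strong as we wish, and a barrier then
contradicts the upper bound in \eqref{eq:main}.

Section \ref{sec:prel} contains definitions and an approximation
lemma. Section \ref{sec:flat} studies horizontal segments on which a
convex function is affine. The oscillation estimate is proved in
Section \ref{sec:osc}, and the regularity theorem in Section
\ref{sec:reg}. Three elementary barriers are constructed in the
Appendix.

\section{Preliminaries, $\cH$--convexity and boxes}\label{sec:prel}

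Points of $\HH^1$ are written $p=(z,t)$, with $z=(x,y)\in\R^2$, and
\[
(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12\omega(z,z')\big),\qquad
\omega(z,z')=xy'-yx'.
\]
The horizontal vector fields are $X=X_1=\p_x-\frac y2\p_t$ and
$Y=X_2=\p_y+\frac x2\p_t$, so $[X,Y]=\p_t$. We set $\nabla u=(Xu,Yu)$
and $\cH(u)=\big[\frac12(X_iX_j+X_jX_i)u\big]$. We write
$p+\tau=(z,t+\tau)$, $\|p\|=(|z|^4+t^2)^{1/4}$ and
$d(p,q)=\|p^{-1}q\|$. The open unit disc of $\R^2$ is $D$, and
$Q_r=\{|z|<r,\ |t|<r^2\}$.

The horizontal lines are the straight lines $s\mapsto p\,(se,0)$. Those
through $p$ fill a plane $H_p$. Every nonvertical plane is $H_c$ for
exactly one point $c$, its \emph{center}. We identify $H_0$ with
$\R^2$.

\subsection{$\cH$--convex functions}
A continuous function is \emph{$\cH$--convex} if it is convex on every
horizontal segment in its domain. Two points $(z,t)$, $(z',t')$ lie on
a horizontal line exactly when $t'-t=\frac12\omega(z,z')$. Thus, for
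$0\le s\le1$ and $\omega=\omega(z,z')$, an $\cH$--convex function
satisfies
\begin{equation}\label{eq:chord}
u\big(sz+(1-s)z',t\big)\le
s\,u\big(z,t-\tfrac{1-s}2\omega\big)+(1-s)\,u\big(z',t+\tfrac s2\omega\big).
\end{equation}
The word affine has its Euclidean meaning. An affine function $\ell$
\emph{supports} $u$ at $p$ if $\ell(p)=u(p)$ and $\ell\le u$ on the
horizontal segments through $p$.

\begin{lemma}\label{lem:hull}
Let $u$ be $\cH$--convex in a convex open set containing the sets
below, and let $M\ge0$. The constants $c,C$ are absolute.
\begin{enumerate}
\item[(a)] If $|z_i|\le R$ and $u\le M$ on each
$\{z_i\}\times[-T-R^2,T+R^2]$, then $u\le M$ on
$\conv\{z_i\}\times[-T,T]$.
\item[(b)] If $u\le M$ on $\{(x,y,xy/2):|x|,|y|\le1\}$, then $u\le M$
on $Q_c$.
\item[(c)] If $u\le M$ on $Q_1$ and $u(0)\ge0$, then on $Q_{1/2}$ both
$|u|$ and the Lipschitz constant of $u$ for $d$ are at most $CM$.
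\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use \eqref{eq:chord} twice. For (b), put $\tau=t-xy/2$. Along
the horizontal line with direction $(1,\pm1)$ through a given point,
this coordinate equals $\tau-ys\mp s^2/2$. For one choice of sign it
vanishes on both sides of $s=0$, at small values of $s$. Part (c)
follows from convexity in one variable, by joining points with a
bounded number of horizontal segments; see also \cite{LMS}.
\end{proof}

\subsection{Viscosity solutions}
\begin{definition}
Let $\lambda\ge0$ and $u\in C(\Omega)$. We call $u$ a
$\lambda$--subsolution if $\cH(\phi)\ge0$ and
$\det\cH(\phi)\ge\lambda^2$ wherever a smooth $\phi$ touches $u$ from
above. We call $u$ a $\lambda$--supersolution if
$\det\cH(\phi)\le\lambda^2$ wherever a smooth $\phi$ with $\cH(\phi)>0$
touches $u$ from below. A solution of \eqref{eq:main} is a
$1$--subsolution that is also a $\Lambda$--supersolution.
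\end{definition}

For linear degenerate elliptic operators with smooth coefficients,
continuous viscosity subsolutions and distributional subsolutions
coincide \cite{I}. Hence $u$ is a $\lambda$--subsolution if and only if
\begin{equation}\label{eq:lin}
\trace(S\,\cH(u))\ge2\lambda\quad\text{in distributions, for all $S>0$
with $\det S=1$.}
\end{equation}
Averages of left translates, and in particular left mollifications,
preserve \eqref{eq:lin}. The $0$--subsolutions are the $\cH$--convex
functions, and adding one of them to a $\lambda$--subsolution gives a
$\lambda$--subsolution. Testing \eqref{eq:lin} with a cutoff function
gives
\begin{equation}\label{eq:lower}
\osc_{Q_1}u\ge c\lambda .
\end{equation}
We shall often use the following \emph{comparison principle}. If $U$ is
a $\lambda$--supersolution and $V$ is a $\lambda$--subsolution in a
bounded open set, and both are continuous on its closure, then $U-V$
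attains its minimum on the boundary. To see this, mollify $V$ and add a
small multiple of $|z|^2$.

We call a function \emph{regular} if it is $\cH$--convex and locally
semiconcave in the Euclidean sense. A regular function is locally
Lipschitz in the Euclidean sense, $\cH(u)$ is locally bounded, and
$\nabla u$ is continuous. The next lemma combines a penalization as in
\cite{Be} with the averaging of translates used in \cite{BT}.

\begin{lemma}\label{lem:approx}
On every open set $O'\Subset\Omega$, a solution of \eqref{eq:main} is a
uniform limit of regular solutions of \eqref{eq:main}.
\end{lemma}

\begin{proof}
Take $O'\Subset O\Subset\Omega$ and $0<\delta<1/3$. Let $u_\delta$ be a
left mollification of $u$ with $|u_\delta-u|\le\delta$ on $\bar O$. Let
$0\le\chi\in C_0^\infty(O)$ equal $1$ on $O'$. Let $\beta$ be smooth
and nondecreasing, equal to $1$ on $(-\infty,0]$ and to $\Lambda$ on
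$[\delta,\infty)$. Consider all continuous $\phi$ on $O$ such that
\[
u_\delta\le\phi\le u_\delta+\chi,\qquad
\trace(S\,\cH(\phi))\ge2\beta(\phi-u_\delta)\ \text{ for all $S$ as in
\eqref{eq:lin}.}
\]
This family contains $u_\delta$, is closed under maxima, and is locally
equicontinuous. So it has a largest member $w$. Comparison on the set
$\{w>u+2\delta\}$, where $w$ is a $\Lambda$--subsolution, shows that
this set is empty. Thus $|w-u|\le2\delta$, and $w<u_\delta+\chi$ in
$O'$. Since $\beta\le\Lambda$, the usual perturbation in Perron's
method shows that $w$ is a $\Lambda$--supersolution in $O'$.

Let $g\in\HH^1$ have small Euclidean norm $|g|$. If $C$ is large, the
function $\phi=w(g\,\cdot)-C|g|$ satisfies the differential inequality
and $\phi\le u_\delta+\chi$ in a neighborhood of the support of $\chi$.
Hence $\max(\phi,u_\delta)$, extended by $u_\delta$, is in the family.
So $\phi\le w$, and $w$ is Lipschitz. Since $\beta$ is smooth, the same
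argument now applies to
\[
\phi=\tfrac12\big(w(g\,\cdot)+w(g^{-1}\cdot)\big)+C|g|^2|z|^2-C'|g|^2 ,
\qquad C'\gg C\gg1.
\]
The points $gp$ and $g^{-1}p$ have Euclidean midpoint $p$, so $w$ is
semiconcave.
\end{proof}

\subsection{Boxes}
For a $2\times2$ matrix $A$ with $\det A>0$, the map
$\delta_A(z,t)=(Az,(\det A)\,t)$ is an automorphism of $\HH^1$. We
write $\delta_r$ when $A=rI$, and $|A|$ for the operator norm. The set
$p\,\delta_AQ_1$ is a \emph{box at $p$ of area $\det A$}. If $\ell$ is
affine, the transformation
\begin{equation}\label{eq:rescale}
u\longmapsto\frac{u(p\,\delta_A\,\cdot)-\ell}{\det A}
\end{equation}
preserves $\lambda$--subsolutions and $\lambda$--supersolutions. Define
\[
N(p,a)=N_u(p,a)=\inf\ \frac1a\sup_{p\,\delta_AQ_1}|u-\ell|,
\]
where the infimum is over affine $\ell$ and over the boxes at $p$ of
area $a$ contained in the domain of $u$. For a regular function, round
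boxes show that $N$ is locally bounded for small $a$.

Some of our sequences will not be locally bounded, and for them we use
$\Gamma$--convergence. Every sequence of functions $w_j$ has a
subsequence with a lower semicontinuous $\Gamma$--limit $w_*$, which
may take infinite values. This means that
$\liminf w_j(z_j)\ge w_*(z)$ whenever $z_j\to z$, and that
$w_j(z_j)\to w_*(z)$ for some $z_j\to z$. If $b$ is continuous and
$b<w_*$ on a compact set, then $b<w_j$ there for large $j$. We pass to
subsequences without comment.

\section{Flat segments}\label{sec:flat}

A horizontal segment is \emph{flat} for $u$ if $u$ is affine on it. In
the first two proofs we use the coordinates $(x,y,\tau)$, with
$\tau=t-xy/2$, in which $X=\p_x-y\p_\tau$ and $Y=\p_y$.

\begin{lemma}\label{lem:strict}
A $1$--subsolution has no flat segments.
\end{lemma}

\begin{proof}
Suppose that $u=0$ on a segment of the $x$--axis centered at $0$. Then
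$|u|\le C|y|$ on $\{\tau=0\}$. By Lemma \ref{lem:hull}(b),(c), the
$1$--subsolutions $u(x,sy,s\tau)/s$ converge near $0$, along a sequence
$s\to0^+$, to a $1$--subsolution $\bar u$. On $\{\tau=0,\ y>0\}$ the
limit is linear in $y$.

Apply the same bound around each of these new flat segments. We find an
interval $J\subset(0,\infty)$ such that, for small $x$ and $\tau$, the
convex function $\bar u(x,\cdot,\tau)$ is within $C|\tau|$ of an affine
function on a fixed neighborhood of $J$. Let
$E_k=\{|x|<c,\ y\in J,\ 2^{-k-1}<\tau\le2^{-k}\}$. The measure
$Y^2\bar u$ gives mass at most $C4^{-k}$ to $E_k$. By \eqref{eq:lin},
$X^2\bar u(E_k)\cdot Y^2\bar u(E_k)\ge|E_k|^2$. Hence
$X^2\bar u(E_k)\ge c$ for all large $k$. This is impossible, because
$X^2\bar u$ is a Radon measure.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $W$ be $\cH$--convex near an open flat segment $\Sigma$, and let
$W-Ct^2$ be concave in $t$. Then $\p_tW$ exists and is constant on
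$\Sigma$. If $\ell$ supports $W$ at one point of $\Sigma$ and
$\p_t\ell=\p_tW$ on $\Sigma$, then $\ell$ supports $W$ at every point
of $\Sigma$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ lies on the $x$--axis and that $W=0$ on it.
Since $W$ is locally Lipschitz in $t$, the functions $W(x,sy,s\tau)/s$
converge along a sequence $s\to0^+$ to an $\cH$--convex function $G$.
The limit is Lipschitz in $\tau$, uniformly in $y$. For $y\ge0$ we have
$G(x,y,0)=y\,g(x)$, where $g$ is the right derivative of $W$ along $Y$.

Let $m(x)$ be any measurable choice of a supergradient of
$W(x,0,\cdot)$ at $0$. The function $y\mapsto G(x,y,\tau)-yg(x)$ is
convex and bounded on $(0,\infty)$, so it is nonincreasing. Therefore
\[
G(x,y,\tau)\le yg(x)+m(x)\tau\qquad(y\ge0).
\]
For $|\zeta|\le1$, the horizontal segment with midpoint $(x,1,0)$ and
endpoints $(x\pm s,\,1\pm\zeta,\,\mp s-\zeta s/2)$ now gives
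\[
2g(x)\le\sum_\pm\Big[(1\pm\zeta)\,g(x\pm s)+
\big(\mp s-\tfrac{\zeta s}2\big)\,m(x\pm s)\Big].
\]
Mollify in $x$ and let $s\to0$. The terms of first order give $2g'=m$.
With $\zeta=0$, the terms of second order give $g''\ge2m'$. So
$m'\le0$ in distributions. The automorphism
$(x,y,t)\mapsto(x,-y,-t)$ gives $m'\ge0$.

Thus every choice of $m$ is constant a.e. It follows that the two
one-sided $t$--derivatives of $W$ equal the same constant a.e.\ on
$\Sigma$. One of them is convex and the other concave in $x$, so this
holds everywhere. After subtracting a multiple of $t$, we get $g'=0$,
and likewise for the left derivative along $Y$. All horizontal
directional derivatives of $W$ are then constant along $\Sigma$, which
proves the last assertion.
\end{proof}

The next lemma produces long flat segments. Its setting is as follows.
On convex domains exhausting $\HH^1$, we have $\e_j$--supersolutions
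$U_j$ with $\e_j\to0$, and $\cH$--convex functions $V_j$, $W_j^+$,
$W_j^-$ with $|\p_t^2W_j^\pm|\le C_0$. Put $W_j=W_j^++W_j^-$. We assume
that for some $K_*>0$
\begin{equation}\label{eq:touch}
U_j-V_j-W_j\ge K_*(W_j^+-W_j^-)^2,\qquad (U_j-V_j-W_j)(0)\to0 .
\end{equation}
We also assume that $W_j^\pm\to W^\pm$ uniformly near $0$. Let
$\ell^\pm$ be affine functions that support $W^\pm$ at $0$, with
$\p_t\ell^\pm=\p_tW^\pm(0)$. Finally we assume that
\[
\pi:=\ell^+-\ell^-\quad\text{satisfies}\quad\gamma:=\p_t\pi\ne0 .
\]
Since $\pi(0)=0$, the center $c$ of the plane $\{\pi=0\}$ lies in
$H_0$. Write
\begin{equation}\label{eq:not}
\varphi_j^\pm=W_j^\pm-\ell^\pm,\quad w_j^\pm(z)=\varphi^\pm_j(z,0),\quad
m_j^\pm(z)=\p_t\varphi_j^\pm(z,0),\quad w_j=w_j^++w_j^- .
\end{equation}
By convexity along rays, $w_j^\pm\ge-o(1)$ on bounded sets. Let $Z$ be
the zero set of the $\Gamma$--limit $w_*$ of $w_j$. It is closed and
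star-shaped about $0$.

\begin{lemma}\label{lem:rays}
In this setting the following statements hold.
\begin{enumerate}
\item[(a)] If $z_j\to z$ and $w_j(z_j)\to0$, then $m_j^\pm(z_j)\to0$.
\item[(b)] If $c\ne0$, then $Z$ contains the half-line from $c$ through
$0$.
\item[(c)] If $c=0$, then $0\in\conv(Z\cap\{|z|=R\})$ for every $R>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The initial part of the segment from $0$ to $z$ is flat for
$W^\pm$. By Lemma \ref{lem:flat}, $|W^\pm-\ell^\pm|\le C_0t^2$ on the
vertical lines through it. Extrapolating by convexity along rays from
the $t$--axis, we get $\varphi_j^\pm(z_j,t)\ge-Ct^2-o(1)$ for each $t$.
On the other hand, $\varphi_j^\pm(z_j,t)\le t\,m_j^\pm(z_j)+C_0t^2+o(1)$.
This proves (a).

Fix $R$ and a small $\beta>0$. Extrapolation also gives
$\varphi^\pm_j(z,\pm1)\ge-C_R$ for $|z|\le R$, and so
$|m_j^\pm|\le w_j+C_R$. By (a), $|m_j^\pm|\le\beta/2$ where $w_j$ is
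small. Hence, for all small $r$ and then for large $j$,
\[
|\varphi_j^\pm(z,t)-w_j^\pm(z)|\le\beta\,(w_j(z)+r)\qquad
(|z|\le R,\ |t|\le r).
\]
Use $K_*s^2\ge\delta|s|/4-\delta^2/(64K_*)$ in \eqref{eq:touch}, with
$\delta$ small. On this slab we obtain
\[
U_j-V_j-(1-\delta)W_j-\delta(\ell^++\ell^-)\ge
\delta\big(\tfrac12w_j+\tfrac14|\pi|-4\beta r\big).
\]
The left side tends to $0$ at the origin. Let $\mathcal D\ni0$ be an
open subset of the slab and let $b$ be $\cH$--convex on its closure.
Comparison, after adding $\e_j|z|^2/2$ to the subsolution, shows that
\begin{equation}\label{eq:test}
b\le\tfrac12w_*+\tfrac14|\pi|\ \text{ on }\p\mathcal D
\quad\Longrightarrow\quad b(0)\le4\beta r .
\end{equation}

(c) If the claim fails, there is an affine function $l(z)$ with
$l(0)=1$ that is negative on $Z\cap\{|z|=R\}$. Take
$\mathcal D=\{|z|<R,\ |t|<r\}$ and $b=\kappa rl$. Since $\pi=\gamma t$,
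the hypothesis of \eqref{eq:test} holds for a small $\kappa$
independent of $\beta$, and for all small $r$. This is a contradiction
if $\beta<\kappa/4$.

(b) Rotate so that $c$ is on the $x$--axis. Suppose that a point $z_1$
of the open half-line is not in $Z$. Let $I$ be a compact segment of
that open half-line, with $0$ in its interior and with $z_1$ as one
endpoint. Let $l(x)$ be affine, with $l(0)=1$, and negative at the
other endpoint. Take $b_0$ from Lemma \ref{lem:line}, and set
\[
\mathcal D=I^\circ\times\{|y|,|t|<r\},\qquad
b=\kappa\,(b_0/r+\kappa' r\,l).
\]
On $\bar{\mathcal D}$ we have $b_0/r\le C|\pi|-(y^2+t^2)/r$. Choose
$\kappa,\kappa'$ small and independent of $\beta$. Then $b\le|\pi|/4$
on the sides of $\mathcal D$ and on the end where $l<0$. On the end at
$z_1$, $w_*$ is bounded below by a positive constant for small $r$. So
\eqref{eq:test} gives $\kappa\kappa'\le4\beta$, which is false for
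small $\beta$.
\end{proof}

\section{Oscillation estimate}\label{sec:osc}

\begin{theorem}\label{thm:osc}
Let $u$ be a bounded solution of \eqref{eq:main} and let
$\Omega'\Subset\Omega$. There are positive constants $a_0$ and $N_0$,
depending only on $\Lambda$, $\Omega'$, $\Omega$ and $\osc_\Omega u$,
such that
\[
N(p,a)\le N_0\qquad\text{for all }p\in\Omega',\ 0<a\le a_0 .
\]
\end{theorem}

\subsection{Critical sequences}
A sequence of regular functions $v_j$, defined on open sets containing
$\bar Q_3$, is \emph{critical} if it has these properties.
\begin{enumerate}
\item[(C1)] $v_j$ is an $\e_j$--subsolution and a
$\Lambda\e_j$--supersolution, where $0<\e_j\to0$.
\item[(C2)] The Lipschitz constant of $v_j$ on $Q_3$, for the distance
$d$, tends to $0$.
\item[(C3)] $N_{v_j}(p,a)<1$ for $p\in Q_2$ and $0<a\le1$.
\end{enumerate}
We shall prove that $N_{v_j}(0,a_j)\to0$ for every critical sequence
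and all $a_j\to0$. By (C3),
\begin{equation}\label{eq:zyg}
|v_j(p+\tau)+v_j(p-\tau)-2v_j(p)|\le4\tau\qquad(p\in Q_2,\ 0<\tau\le1).
\end{equation}
It is a standard consequence of \eqref{eq:zyg} that, on a vertical
segment of length $T$, the function $v_j$ is within $CT$ of an affine
function of $t$.

Suppose that $p_j\in Q_{1/2}$, $a_j\to0$ and $N_{v_j}(p_j,a_j)\ge c>0$.
Let $p_j\delta_{A_j}Q_1$ be a box of area $a_j$ given by (C3). We claim
that $|A_j|\to0$. Otherwise its longest axis contains a vector $\xi_j$
of fixed small length. For $0<s<1$, take $\xi_j'\perp\xi_j$ with
$\omega(s\xi_j,\xi_j')=Ca_j$. By convexity along $\xi_j$ and by (C2),
\[
v_j-v_j(p_j)-\nabla v_j(p_j)\cdot(z-z(p_j))\le(4s+o(1))\,a_j
\]
at the points $p_j(xs\xi_j,0)(y\xi_j',0)$ with $|x|,|y|\le1$. Lemma
\ref{lem:hull}(b),(c) gives $N_{v_j}(p_j,a_j)\le Cs+o(1)$, which is
false for small $s$.

We \emph{normalize at $(p_j,a_j)$} by applying \eqref{eq:rescale} to
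$v_j$ with $p_j$ and $A_j$. This gives functions $U_j$, on domains
exhausting $\HH^1$, with
\[
U_j(0)=0,\qquad\nabla U_j(0)=0,\qquad|U_j|\le C\ \text{ on }Q_1 .
\]
They satisfy (C1) and \eqref{eq:zyg}. So they converge locally
uniformly on $D\times\R$ to a function $U$. We call $k(t)=U(0,t)$ the
\emph{profile}.

Let $\rho(\sigma)=c\,(1-\sigma^2)_+^4$ have integral one, and let
$\rho_s=\rho(\cdot/s)/s$. In this section convolutions are taken in
$t$, and
\[
P_sv=v*\rho_s-v .
\]

\subsection{The concave case}
\begin{proposition}\label{pro:concave}
Let $v_j$ be critical, and suppose that $P_sv_j\le o(1)\,s$ on $Q_1$,
uniformly for $0<s\le1$. Then $N_{v_j}(0,a_j)\to0$ whenever $a_j\to0$.
\end{proposition}

\begin{proof}
Suppose that $N_{v_j}(0,a_j)\ge c$, and normalize at $(0,a_j)$. Modulo
affine functions, the restrictions of the $U_j$ to vertical lines form
a precompact family, and all their limits are concave. So on bounded
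sets $U_j$ is concave in $t$ up to an error $o(1)$. In particular $U$
is concave in $t$. By \eqref{eq:zyg} it is Lipschitz in $t$, uniformly
on $D\times\R$.

If $k$ is not affine, then $k(Tt)/T$ converges, as $T\to\infty$, to a
piecewise linear function with a corner at $0$. Replace $a_j$ by
$T_ja_j$, where $T_j\to\infty$ slowly. The corner keeps $N$ bounded
below. Thus in all cases we may assume that $k$ is affine on
$(-\infty,0]$. Subtracting a multiple of $t$, we have $k=0$ there and
$k\le0$ everywhere.

We first show that $\mu(z):=\lim_{T\to\infty}U(z,-T)/T$ vanishes near
$z=0$. By (C3), $|U_j|\le CT$ on some box at $0$ of area $T$. If its
longest semiaxis has length at most $T$, the box contains $D$.
Otherwise, apply Lemma \ref{lem:hull}(a),(c) to a part of that axis of
length $cT$ and a short transversal segment in $D$. In both cases there
are matrices $B=B_{T,j}$ with
\[
\det B=cT,\quad|B^{-1}|\le C,\quad|U_j|\le CT\ \text{ on }\delta_BQ_1 .
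\]
Let $j\to\infty$ and then $T\to\infty$. The matrices $B^{-1}$ converge
to a matrix $M$. The functions $(U_j\circ\delta_B)/\det B$ converge to
an $\cH$--convex function $\hat U$ that is concave in $t$, and
$\hat U(Mz,t)=|t|\mu(z)$ for small $z$ and $-1<t\le0$. If $Mz=0$, this
gives $\mu(z)=\mu(0)=0$. If $Mz\ne0$, the segment through $\pm Mz$ is
flat for $\hat U$, and Lemma \ref{lem:flat} gives $\mu(z)=0$.

It follows that $\nabla U_j(0,-T)/T\to0$ as $j\to\infty$ and then
$T\to\infty$. Use concavity in $t$ on $[-T,s]$, and bound $U_j(z,-T)$
from below by its tangent plane at $(0,-T)$. For bounded $z$ and
bounded $t<s$ we get
\begin{equation}\label{eq:mono}
U_j(z,t)\ge(1-o(1))\,U_j(z,s)-o(1).
\end{equation}
So the $\Gamma$--limit $U_*$ of $U_j$ is nonincreasing in $t$, and it
is nonnegative for $t\le0$. Let $V(z)=\sup_tU_*(z,t)$. It is lower
semicontinuous and $V(0)=0$. It is convex by \eqref{eq:chord}, because
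\eqref{eq:mono} allows us to raise the two endpoints until they lie on
a horizontal line.

Suppose that $V$ does not vanish on any line through $0$. Take
$\mathcal D$ and $b$ from Lemma \ref{lem:convex}. For large $T$ and
then large $j$, we have $U_j(z,t-T)>b$ on $\p\mathcal D$, while
$U_j(0,-T)\to0<b(0)$. This contradicts the comparison principle.

Hence $V$ vanishes on a line $\R e$, $|e|=1$. For each $R$ there are,
by \eqref{eq:mono}, points $z_j^\pm\to\pm Re$ such that $U_j\le o(1)$
on bounded vertical segments over them. Over $\pm16e^\perp/R$ we have
$U_j\le k+C/R+o(1)\le C/R+o(1)$. By Lemma \ref{lem:hull}(a),(c),
$|U_j|\le C/R+o(1)$ on the box of area one with semiaxes $Re/4$ and
$4e^\perp/R$. Since $R$ is arbitrary, $N_{v_j}(0,a_j)\to0$, a
contradiction.
\end{proof}

\subsection{Convex corners do not occur}
\begin{proposition}\label{pro:convex}
Every critical sequence satisfies $P_sv_j\le o(1)\,s$ on $Q_1$,
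uniformly for $0<s\le1$.
\end{proposition}

\begin{proof}
Suppose not. Let $n_j(r)$ be the supremum of $P_sv_j/s$ over $s\le1$
and over the $r$--neighborhood of $Q_1$, for $r\le1/4$. These functions
of $r$ are monotone, and bounded between two positive constants. By the
pigeonhole principle, each $n_j$ increases by only $o(1)$ on some
interval whose length tends to $0$ as slowly as we wish. Translate to
an almost maximizing point and dilate. We obtain a critical sequence, a
number $n>0$ and scales $L=L_j$ such that
\begin{equation}\label{eq:max}
P_sv_j\le(n+o(1))\,s\ \text{ on }Q_2\ \ (s\le1),\qquad
P_Lv_j(0)=(n+o(1))\,L .
\end{equation}
By (C2), $L_j\to0$. We shall use a small parameter $\theta$. Unless
indicated, constants may depend on $n$ and $\Lambda$ but not on
$\theta$ or $j$. The symbol $o(1)$ refers to $j\to\infty$ with $\theta$
fixed.

\medskip\noindent\emph{Step 1. A touching inequality.}
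The screw motions $R_s(z,t)=(e^{2is}z,\,t+s)$ are automorphisms
followed by translations, so they preserve $\cH$--convexity. On $Q_1$
we have $d\big(R_sp,\ p+s(1-|z|^2)\big)\le C|s|$ for small $s$. Define
\[
\chi(p)=\int v_j(R_sp)\rho_L(s)\,ds-v_j(p)+nL\big(\tfrac12|z|^2-t^2\big).
\]
Then $\chi+v_j$ is $\cH$--convex in $Q_1$, and $\chi(0)=P_Lv_j(0)$. By
(C2) and \eqref{eq:max},
\[
\chi\le nL\big(1-\tfrac12|z|^2-t^2+o(1)\big)\quad\text{on }\bar Q_1 .
\]

The even measure $\varsigma=4\rho-\rho_2-3\delta_0$, where $\delta_0$
is the Dirac mass, has vanishing moments of orders $0$, $1$ and $2$.
Define $g$ by $g'=-\varsigma*\rho_\kappa$, for a small $\kappa$. Then
$g$ is supported in $[-5/2,5/2]$ and is orthogonal to affine functions.
Put
\[
G_s(p)=\frac1s\int v_j(p+s\sigma)\,g(\sigma)\,d\sigma .
\]
By \eqref{eq:zyg}, $|G_s|\le C$ and
$s\,\p_tG_s=(4P_sv_j-P_{2s}v_j)/s+O(\kappa)$. Fix $\kappa$ so that the
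error is less than $n/10$. By \eqref{eq:max}, for large $j$,
\begin{equation}\label{eq:slope}
P_sv_j(p)\ge\tfrac45ns\quad\Longrightarrow\quad s\,\p_tG_s(p)\ge n .
\end{equation}

Fix $\eta>0$ such that $4\eta\sup|G_s|\,|g|\le\rho_3$, and put
$F_s=P_{3s}v_j+\eta sG_s^2$. Then $|F_s|\le Cs$. Let $p_j$ be a maximum
point in $\bar Q_1$ of
\[
P_Lv_j+\chi+\mu\theta F_L+\mu F_{\theta L},
\]
where $\mu$ is a small constant. Comparing with the value at $0$, we
find that
\begin{equation}\label{eq:pj}
p_j\in Q_{1/2},\qquad P_Lv_j(p_j)\ge(n-C\mu\theta-o(1))\,L .
\end{equation}
In particular $N_{v_j}(p_j,L)\ge c$, and we normalize at $(p_j,L)$.
From now on $G_s$ is computed from $U_j$.

Expand each square about its value at $p_j$. By the choice of $\eta$,
the term linear in $G_s$ leaves at least one half of the positive
kernel $\rho_{3s}$. With $c_*=2+\mu\theta+\mu\le4$, maximality
therefore gives
\[
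c_*U_j\ge V_j'+U_j*\rho+\tfrac{\mu\theta}2\,U_j*\rho_3
+\mu\theta\eta\big[(G_1-G_1(0))^2+(G_\theta-G_\theta(0))^2\big].
\]
Here $V_j'$ is $\cH$--convex, equality holds at $0$, and the inequality
holds on the image of $Q_1$. We put it in the form \eqref{eq:touch} in
two ways:
\begin{align*}
\text{(I)}&\quad W_j=\tfrac{\mu\theta}{2c_*}\,U_j*\rho_3,&
W_j^\pm&=\tfrac12W_j\pm\kappa_1\big(G_1-G_1(0)\big);\\
\text{(II)}&\quad W_j=\tfrac1{c_*}\,U_j*\rho,&
W_j^\pm&=\tfrac12W_j\pm\kappa_2\big(G_\theta-G_\theta(0)\big).
\end{align*}
The unused square is dropped, and the other terms form $V_j$. The
constants $\kappa_1,\kappa_2>0$ depend on $\theta$. We take them so
small that the kernels of $W_j^\pm$ are nonnegative and have two
derivatives bounded independently of $\theta$. Thus $W^\pm_j$ are
$\cH$--convex and $|\p_t^2W_j^\pm|\le C_0$, with $C_0$ independent of
$\theta$. As $\ell^\pm$ we take the limits of the \emph{tangent
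functions} of $W_j^\pm$ at $0$. These are the affine functions with the
same value, horizontal gradient and $t$--derivative.

\medskip\noindent\emph{Step 2. The profile has a corner.}
Use (I). By \eqref{eq:slope} and \eqref{eq:pj}, $\gamma\ne0$. By Lemma
\ref{lem:rays}, $Z$ is unbounded. Let $\bar U_j=U_j*\rho_s$ with $s$
small, let $\bar k=k*\rho_s$, and let
$\xi(t)=\lim\nabla\bar U_j(0,t)$.

Take $z\in Z$ and $z_j\to z$ with $w_j(z_j)\to0$. The number $w_j(z_j)$
is, up to $o(1)$, a weighted integral of the nonnegative functions
$U_j(z_j,\sigma)-U_j(0,\sigma)-\nabla U_j(0,\sigma)\cdot z_j$ over
$|\sigma|<3$. Hence $\bar U_j(z_j,t)\to\bar k(t)+\xi(t)\cdot z$ for
$|t|<3-s$. The initial part of the ray toward $z$ is thus flat at each
of these levels. By Lemma \ref{lem:flat}, $\xi(t)\cdot z$ does not
depend on $t$.

Choose $z'\perp z$ with $\omega(z,z')=4\tau$. Apply \eqref{eq:chord} to
$(z,t-\tau)$ and $(z',t+\tau)$, and bound the value at the midpoint
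from below by the tangent plane at $(0,t)$. This gives
$2\bar k(t)\le\bar k(t-\tau)+\bar k(t+\tau)+C\tau/|z|$. Letting
$|z|\to\infty$, we conclude that $k$ is convex on $(-3,3)$.

So $\psi(s)=P_sk(0)$ is convex on $[0,2]$. We know that
$\psi(2)\le2n$ and $\psi(1)\ge n-C\mu\theta$. Hence
\[
\psi(\theta)\ge\psi(1)-(1-\theta)\big(\psi(2)-\psi(1)\big)
\ge(n-2C\mu)\,\theta .
\]
Fix $\mu$ so that $2C\mu\le n/10$. By \eqref{eq:slope},
$\p_tG_\theta(0)\ge n/\theta$ for large $j$.

\emph{From now on we use (II).} We have shown that
\begin{equation}\label{eq:K}
K:=K_*\gamma^2\ge\frac{\mu\eta n^2}{4\theta}.
\end{equation}
So $K$ is as large as we please. We write $\e=\e_j$. The function $W_j$
is an $\e/4$--subsolution.

Let $\Omega_*$ be the interior of $\conv(D\cup Z)$. By Lemma
\ref{lem:rays}(a), and because $P_1U_j$ is bounded, $U_j$ is bounded on
bounded vertical segments over suitable points tending to any $z\in Z$.
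By Lemma \ref{lem:hull}, we may assume that $U_j$ converges locally
uniformly on $\Omega_*\times\R$. We record a consequence.

\begin{enumerate}
\item[($*$)] Let $\Sigma\subset Z\cap\Omega_*$ be a compact segment
with $0$ in its interior. Then $U_j-V_j-W_j\to0$ and $\pi=0$ on
$\Sigma$.
\end{enumerate}
Indeed, $U*\rho$ is affine on $\Sigma$, and hence so is $U$. The
nonnegative function $U_j-V_j-W_j$ is therefore concave on $\Sigma$ up
to $o(1)$, and it vanishes at an interior point. The assertion about
$\pi$ follows from \eqref{eq:touch}.

\medskip\noindent\emph{Step 3. If $\theta$ is small, the center $c$ is
not in $\Omega_*$.}
Suppose that $c\in\Omega_*$. If $c\ne0$, Lemma \ref{lem:rays}(b) gives
a flat segment that starts at $c$ and passes through $0$. By ($*$),
Lemma \ref{lem:flat} and continuity, the hypotheses of Lemma
\ref{lem:rays} hold with the origin moved to $c$, and with the same
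$\ell^\pm$. So we may assume that $c=0$ and $\pi=\gamma t$. Put
$f_j=U_j-V_j-\ell^+-\ell^-$. Then
\begin{equation}\label{eq:f}
f_j\ge\varphi_j^++\varphi_j^-+K_*(\pi+\varphi_j^+-\varphi_j^-)^2,
\qquad f_j(0)\to0 .
\end{equation}

Over the segments from $0$ to points $z_j$ with $w_j(z_j)\to0$ we have
$\varphi_j^\pm\le C_0t^2+o(1)$, by Lemma \ref{lem:rays}(a). By Lemma
\ref{lem:rays}(c) there are two possibilities.
\begin{itemize}
\item The origin is interior to a triangle with vertices in $Z$. We
shorten the three segments so that $0$ is the centroid, and make the
triangle equilateral by a map $\delta_B$ with $\det B=1$.
\item For arbitrarily large $R$ there is a unit vector $e$ with
$\pm Re\in Z$. We add the points $\pm e^\perp/R$, over which
$\varphi_j^\pm\le C_0t^2+O(1/R)$. We map the four points to the
vertices of a square by some $\delta_B$ with $\det B=1$, and let
$R\to\infty$ slowly with $j$.
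\end{itemize}
These maps preserve \eqref{eq:f} and $\pi$. In both cases Lemma
\ref{lem:hull}(a),(c), applied at each small scale, gives
\begin{equation}\label{eq:quartic}
|\varphi_j^\pm(q)|\le C\|q\|^4+o(1)\quad\text{near }0,
\end{equation}
with $C$ depending only on $C_0$.

On a small circle $\{|z|=r,\ t=0\}$ it follows that
$|\nabla\varphi_j^\pm|\le Cr^3+o(1)$, whereas
$\nabla\pi=\frac\gamma2(-y,x)$. By degree theory, the continuous field
$\nabla(W_j^+-W_j^-)$ vanishes at points $c_j\to0$. Move the origin to
$c_j$, and in \eqref{eq:not} and \eqref{eq:f} replace $\ell^\pm$ by the
tangent functions of $W^\pm_j$ there. Then \eqref{eq:f} and
\eqref{eq:quartic} still hold. Moreover $w_j^\pm\ge0$ everywhere, and
$\pi=\gamma_jt+o(1)$ with $\gamma_j\to\gamma$ and no term in $z$. We
omit the index $j$ from now on.

Fix a small $\tau>0$, depending on $\theta$, and let $j$ be large. We
claim that $\varphi^\pm(z,\tau),\ \varphi^\pm(z,-\tau)\ge-C\tau^2$ for
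all $z$ in the domain. For $|z|\le\sqrt\tau$ this is
\eqref{eq:quartic}. Otherwise, join $(z,\tau)$ by a horizontal segment
to a point $(z',-\tau)$ with $|z'|\le4\sqrt\tau$. The midpoint lies in
$H_0$, where $\varphi^\pm\ge0$, and \eqref{eq:quartic} applies at the
second endpoint. The same argument works for $(z,-\tau)$. Since
$|\p_t^2\varphi^\pm|\le C_0$, the claim gives
\begin{equation}\label{eq:m}
\tau|m^\pm|\le w^\pm+C\tau^2,\qquad
|\varphi^\pm-w^\pm|\le\tfrac12w^\pm+C\tau^2\quad(|t|\le\tau/2).
\end{equation}
Insert this in \eqref{eq:f}, treating the cases $w\le4K\tau^2$ and
$w>4K\tau^2$ separately. For $\tau$ small we get
\begin{equation}\label{eq:gain}
f\ge\tfrac14w+\tfrac12Kt^2-C_1\tau^2\qquad(|t|\le\tau/2),
\end{equation}
with $C_1$ independent of $\theta$. Let $h=16(C_1+1)\tau^2$ and
$S=\{w\le h\}$.

The star-shaped set $S$ does not reach the boundary of the domain.
Otherwise some $z\in S$ would correspond, in the variables of $v_j$, to
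a point at distance $1/4$ from the base point. Each $(z,t)$ with
$|t|\le\tau$ could then be joined to $H_0$ by a horizontal segment of
length $O(L)$ in those variables. Restore the affine function that was
subtracted in the normalization; this does not change $\gamma$, $w^\pm$
or $m^\pm$. Up to constants, $W^\pm$ are then averages of translates of
$v_j/L$. By (C2) we would get
$W^\pm(z,t)\ge W^\pm(z,0)-w^\pm(z)-o(1)$, and hence
$|\p_tW^\pm(z,0)|\le C\tau$. Together with \eqref{eq:m}, this gives
$|\gamma|\le C\tau$, which is false for small $\tau$.

Choose $z_1,z_2\in S$ maximizing $\omega(z_1,z_2)=R^2$. After a map
$\delta_B$ with $\det B=1$, we may assume that $z_i=Re_i$. By
maximality, $S\subset\{|z|\le\sqrt2R\}$. Lemma \ref{lem:plane} gives a
$\Lambda\e$--subsolution $Kt^2/4+\psi$ with
$0\le\psi\le C\e^{3/2}K^{-1/2}|z|$. If $K$ is large, \eqref{eq:gain}
shows that $f-Kt^2/4\ge3\tau^2$ on the boundary of
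$\{w<h\}\times\{|t|<\tau/2\}$. Since $f(0)\to0$, comparison gives
$\max_S\psi\ge2\tau^2$. That is,
\begin{equation}\label{eq:R}
R\ge c\,\tau^2\e^{-3/2}\sqrt K .
\end{equation}

On the other hand, put $\varphi=\varphi^++\varphi^-$. By \eqref{eq:m}
and convexity, $\varphi(sz_i,t)\le C_0t^2+Cs\tau^2$ for $0\le s\le1$
and $|t|\le\tau/2$. For a small constant $\kappa'$, apply Lemma
\ref{lem:hull}(a),(c) to the triangle with vertices $0$,
$\sqrt{\kappa'\e}\,e_1$ and $\sqrt{\kappa'\e}\,e_2$. It gives a box of
area $c\kappa'\e$ on which
$|\varphi|\le C(\kappa'\e)^2+C\tau^2\sqrt{\kappa'\e}/R$. Since
$\varphi$ is an $\e/4$--subsolution, \eqref{eq:lower} shows that this
bound is at least $c\kappa'\e^2$. Fixing $\kappa'$ small, we get
$R\le C\tau^2\e^{-3/2}$. With \eqref{eq:R} this gives $K\le C$, which
contradicts \eqref{eq:K} for small $\theta$.

\medskip\noindent\emph{Step 4. Normalization at a smaller scale.}
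We now know that $c\notin\Omega_*$, so $|c|\ge1$. We return to the
origin of Step 1, where equality holds exactly in \eqref{eq:touch}. In
\eqref{eq:not} and \eqref{eq:f} we use the tangent functions of
$W_j^\pm$ at $0$, and we omit the index $j$. Thus $w^\pm\ge0$,
$f(0)=0$, and $\pi=\gamma(t+\nu\cdot z)$. Here $|\nu|=|c|/2\ge1/3$ and
$\nu\cdot c=0$, where $c$ now denotes the center for the index $j$.

Let
\[
S_h=\{z: w(z)+w(-z)\le h\}.
\]
For $h$ small and $j$ large, $S_h\subset\{|z|<2|c|\}$. Otherwise $Z$
would contain two points $\pm z$ with $|z|=2|c|$. By ($*$) they would
be parallel to $c$, and $c$ would belong to $\Omega_*$.

Let $w_\sigma(z)=U_j(z,\sigma)-U_j(0,\sigma)-\nabla U_j(0,\sigma)\cdot z\ge0$,
so that $c_*w=\int w_\sigma\rho\,d\sigma$. For $|z|\le R$, the function
$\sigma\mapsto w_\sigma(z)$ is within $C_R$ of an affine function on
$[-1,1]$. So it is at most $C_R(1+w)$ there. The derivatives of the
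kernels of $W^\pm$ are bounded by $C\rho^{3/4}$. H\"older's inequality
gives
\begin{equation}\label{eq:E}
|m^\pm(z)-E^\pm\cdot z|\le C_{R,\theta}\,(w^{3/4}+w)\qquad(|z|\le R).
\end{equation}
The vectors $E^\pm$ are integrals of $\nabla U_j(0,\sigma)$ against
those derivatives, so $|E^\pm|\le C$. Put $E=E^++E^-$.

Let $a(h)$ be the maximum of $\omega$ on $S_h\times S_h$, and let
$\vartheta(h)=\max_{S_h}|\nu\cdot z|$. Both tend to $0$ with $h$, by
Lemma \ref{lem:strict}. Also $\vartheta(h)\ge ch$ for small $h$, and
$S_{2h}\subset2S_h$. So we can choose $h=h_j\to0$ such that
\begin{equation}\label{eq:height}
\e/\sqrt K\le a+\vartheta\le4\e/\sqrt K .
\end{equation}
Let $B$ be the matrix whose columns $z_1,z_2\in S_h$ satisfy
$\omega(z_1,z_2)=a$. Then $B^{-1}S_h\subset[-1,1]^2$. By \eqref{eq:E}
and Young's inequality, for $(z,t)$ in a bounded set,
\begin{equation}\label{eq:exp}
\varphi^\pm(Bz,at)=w^\pm(Bz)+at\,E^\pm\cdot Bz+o(1)\,w(Bz)+O(a^2),
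\end{equation}
where the constant in $O(a^2)$ does not depend on $\theta$.

Apply \eqref{eq:chord} to the four sides of the parallelogram with
vertices $\pm z_1,\pm z_2$. Since $\varphi^\pm\ge0$ at the midpoints,
we get $a|E^\pm\cdot z_i|\le C(h+a^2)$. By Lemma \ref{lem:hull},
$|\varphi|\le C(h+a^2)$ on $\delta_BQ_c$. Now \eqref{eq:lower} gives
$\e a\le C(h+a^2)$. By \eqref{eq:height}, for $K$ large,
\begin{equation}\label{eq:ah}
\e a\le Ch,\qquad a(a+\vartheta)\le Ch/\sqrt K,\qquad
a|E^\pm\cdot z_i|\le Ch .
\end{equation}
Put $\tilde w=(w\circ B)/h$, $\tilde\varphi=(\varphi\circ\delta_B)/h$
and $\tilde E=(a/h)B^TE$. The vectors $\tilde E$ are bounded. On
bounded sets,
\begin{equation}\label{eq:exp2}
\tilde\varphi=(1+o(1))\,\tilde w+t\,\tilde E\cdot z+O(a^2/h).
\end{equation}

Consider any sequence of these functions along which $a^2/h\to0$ and
the term $o(1)$ tends to $0$. Let $\bar w$ be the $\Gamma$--limit of
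$\tilde w$, and let $\bar E=\lim\tilde E$. Near $0$ the functions
$\tilde\varphi$ converge uniformly to $\bar w+t\bar E\cdot z$. We need
two facts.
\begin{enumerate}
\item[(F1)] For a unit vector $e$, $\bar w$ does not vanish at both
$3e$ and $-3e$.
\item[(F2)] If $\bar E=0$, then $\bar w$ is convex.
\end{enumerate}
The second follows from \eqref{eq:chord} and \eqref{eq:exp2}. For the
first, suppose that $\tilde w(z_j)\to0$ with $z_j\to3e$. Write $2e$ as
a convex combination of $z_j$ and a point tending to $0$. Then
\eqref{eq:chord} gives $\tilde w(2e)\to0$. The same argument would give
$\tilde w(-2e)\to0$, which contradicts $2e\notin B^{-1}S_h$.

\medskip\noindent\emph{Step 5. The final barrier.}
Suppose first that, for some $\theta$, we have $h\ge c(a+\vartheta)$
along a subsequence. Then $a^2/h\to0$ and $\e a/h\to0$. By Lemma
\ref{lem:rays}(a) and \eqref{eq:E}, $E\cdot z_i\to0$, so $\bar E=0$. By
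(F1) and (F2), Lemma \ref{lem:convex} applies to $\bar w$. The function
$(f\circ\delta_B)/h$ is a $(\Lambda\e a/h)$--supersolution minus an
$\cH$--convex function. It vanishes at $0$ and lies above
$\tilde\varphi$. This contradicts the comparison principle.

So $h/(a+\vartheta)\to0$ for each small $\theta$. We now let
$\theta\to0$, and for each $\theta$ choose $j$ so large that all the
errors above tend to zero on every bounded set. By \eqref{eq:ah},
$a^2/h\to0$. The affine functions
\[
\tilde\pi=(at+\nu\cdot Bz)/(a+\vartheta)
\]
converge to a nonconstant affine function $\bar\pi$ with
$\bar\pi(0)=0$.

Put $\delta=\e a/(Ch)$, with $C$ as in \eqref{eq:ah}, so that
$\delta\le1$. Let
\[
\tilde f=\frac{(f-(1-\delta)\varphi)\circ\delta_B}{\delta h}.
\]
This is a $\Lambda'$--supersolution minus an $\cH$--convex function,
with $\Lambda'=C\Lambda$ fixed, and $\tilde f(0)=0$. By \eqref{eq:f},
\eqref{eq:exp} and \eqref{eq:ah},
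\[
\tilde f\ge\tilde\varphi+\frac{K(a+\vartheta)^2}{\delta h}
\big(\tilde\pi+o(1)(1+\tilde w)\big)^2 .
\]
By \eqref{eq:height}, the coefficient of the square is at least
$c\sqrt K$, which tends to infinity. Hence the $\Gamma$--limit of
$\tilde f$ is $+\infty$ off the plane $\Pi=\{\bar\pi=0\}$, and it is at
least $\bar w+t\bar E\cdot z$ on $\Pi$.

It suffices to find a bounded open set $\mathcal D\ni0$ and an
$\cH$--convex function $b$ on its closure such that
\begin{equation}\label{eq:final}
b(0)>0,\qquad b<\bar w+t\,\bar E\cdot z\ \text{ on }\Pi\cap\p\mathcal D .
\end{equation}
Indeed, Lemma \ref{lem:plane} then gives a $\Lambda'$--subsolution
$\Psi\ge0$ that is so small on $\Pi\cap\bar{\mathcal D}$ that
$b+\Psi<\tilde f$ on $\p\mathcal D$, far enough along the sequence.
Since $\tilde f(0)=0<b(0)$, this contradicts comparison.

If $\bar E=0$, then \eqref{eq:final} follows from (F1), (F2) and Lemma
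\ref{lem:convex}. Let $\bar E\ne0$. We claim that the line
$\Pi\cap H_0$ contains a compact segment $I$ with the following
properties: $0$ is interior to $I$, the center of $\Pi$ (if there is
one) is not in $I$, and $\bar w>0$ at one endpoint of $I$.

If $\Pi$ is vertical, the claim follows from (F1). Otherwise $B^{-1}c$
converges to the center $\bar c$ of $\Pi$. Decompose $z_i$ along the
orthogonal vectors $c$ and $\nu$. The component along $c$ is at most
$2|c|$ in length. The component along $\nu$ contributes at most
$Ca\vartheta/h\to0$ to $\tilde E$. Since
$\tilde E\cdot B^{-1}c=(a/h)E\cdot c$, we obtain
$|\bar E|\le C|\bar E\cdot\bar c|$. So $\bar c\ne0$, and the
$t$--derivative $\bar E\cdot z$ of $\bar w+t\bar E\cdot z$ is not
constant on any segment of the line. By Lemma \ref{lem:flat}, no such
segment near $0$ is flat. Thus $\bar w>0$ at points of the line
arbitrarily close to $0$, and the claim follows.

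Rotate so that $I$ lies on the $x$--axis. Let $l(x)$ be affine, with
$l(0)=1$, and negative at the other endpoint of $I$. Take
\[
\mathcal D=I^\circ\times\{|y|,|t|<r\},\qquad b=Mb_0+\kappa''l,
\]
with $b_0$ from Lemma \ref{lem:line}. On $\Pi$ we have
$b_0\le-(y^2+t^2)$, and on $\bar{\mathcal D}$ we have
$|t\bar E\cdot z|\le Cr$. Choose first $\kappa''$ and then $r$ small,
so that \eqref{eq:final} holds on the two ends of $\mathcal D$. Then
choose $M$ large, so that it holds on the sides. This completes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:osc}]
Boxes of a fixed area in a bounded set form a precompact family. So by
Lemma \ref{lem:approx}, covering and scaling, it suffices to consider
regular solutions $u$ in $\{\|p\|<2\}$ with $|u|\le M$. Put
$r(p)=1-\|p\|$. We show that
\[
\sup\big\{r(p)\,N_u(p,a):\ \|p\|<1,\ 0<a\le r(p)^2/100\big\}
\le C(\Lambda,M).
\]
The supremum is finite for each $u$. Suppose that it tends to infinity
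along a sequence $u_j$, and let $(p_j,a_j)$ attain at least half of it.
Put $N_j=N_{u_j}(p_j,a_j)$, $r_j=r(p_j)/100$ and
\[
v_j=\frac{u_j(p_j\,\delta_{r_j}\,\cdot)}{5N_jr_j^2}.
\]
The $u_j$ are uniformly Lipschitz for $d$ on the unit ball, and
$r_jN_j\to\infty$. Hence $v_j$ is a critical sequence. It satisfies
$N_{v_j}(0,a_j/r_j^2)=1/5$, and (C2) forces $a_j/r_j^2\to0$. This
contradicts Propositions \ref{pro:convex} and \ref{pro:concave}.
\end{proof}

\section{Caffarelli-type regularity theorem}\label{sec:reg}

Let $u$ be a bounded solution of \eqref{eq:main}. Fix open sets
$\Omega'\Subset\Omega''\Subset\Omega$, and take $a_0,N_0$ from Theorem
\ref{thm:osc} for $\Omega''$. We call $A$ \emph{adapted at
$p\in\Omega''$} if $\det A\le a_0$, the box $p\,\delta_AQ_1$ lies in
$\Omega$, and $|u-\ell|\le N_0\det A$ on it for some affine $\ell$. We
decrease $a_0$ and increase $N_0$ so that $\sqrt{a_0}\,I$ is adapted at
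every $p\in\Omega''$, and so that adapted matrices of every determinant
in $(0,a_0]$ exist there. In this section constants depend only on
$\Lambda$, the domains and $\osc_\Omega u$.

\begin{lemma}[Engulfing property]\label{lem:engulf}
There are $\beta,\sigma\in(0,1/2)$ with the following properties. Let
$A$ be adapted at $p$, let $A'$ be adapted at $q$, and let
$\det A'\le2\det A$.
\begin{enumerate}
\item[(a)] If $q\in p\,\delta_AQ_{1/2}$, then
$|A^{-1}A'|\le C(\det A'/\det A)^\beta$.
\item[(b)] If $p\,\delta_AQ_\sigma$ and $q\,\delta_{A'}Q_\sigma$ meet
at a point of $\Omega''$, then
$q\,\delta_{A'}Q_\sigma\subset p\,\delta_AQ_{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale by \eqref{eq:rescale}, so that $p=0$, $A=I$ and $|u|\le N_0$ on
$Q_1$. By Lemma \ref{lem:strict} and compactness,
\begin{equation}\label{eq:excess}
u(q(z,0))+u(q(-z,0))-2u(q)\ge c\,|z|
\end{equation}
for $q\in Q_{1/2}$ and $|z|=1/8$. By convexity the same holds for
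$|z|\ge1/8$, as long as the segment stays in the domain. For $z\in A'D$
the left side is at most $4N_0\det A'$. So $|A'|\le C$, and
$|A'|\le1/8$ if $\det A'$ is below a fixed constant. Iterating at $q$
proves (a).

For (b), take $A''$ adapted at a common point, with
$\det A''=\min(\det A',a_0)$. By (a), $A^{-1}A''$ and $A'^{-1}A''$ are
bounded. The second matrix has determinant one, so its inverse is
bounded too. Hence $|A^{-1}A'|\le C$, and the inclusion holds for small
$\sigma$.
\end{proof}

\begin{theorem}\label{thm:reg}
Let $u$ be a bounded viscosity solution of $1\le\det\cH(u)\le\Lambda^2$
in $\Omega\subset\HH^1$, and let $\Omega'\Subset\Omega$. There are
$\alpha,\e,r_0\in(0,1)$ and $C$, depending only on $\Lambda$,
$\Omega'$, $\Omega$ and $\osc_\Omega u$, such that the following hold.
\begin{enumerate}
\item[(i)] $\nabla u$ exists and is $\alpha$--H\"older continuous on
$\Omega'$ for the distance $d$. For $p\in\Omega'$ and $|z|\le r_0$,
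\[
C^{-1}|z|^{1+1/\alpha}\le u(p(z,0))+u(p(-z,0))-2u(p)\le C|z|^{1+\alpha}.
\]
\item[(ii)] $|u(p+\tau)+u(p-\tau)-2u(p)|\le C\tau$ for $p\in\Omega'$
and $0<\tau\le r_0$.
\item[(iii)] The distributional derivatives $X_iX_ju$, $i,j=1,2$, are
functions, and $\|X_iX_ju\|_{L^{1+\e}(\Omega')}\le C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (ii) is immediate from Theorem \ref{thm:osc}. It implies that
$|u(p+\tau)-u(p)|\le C\tau\log(1/\tau)$ for small $\tau$.

Let $A$ be adapted at $p$, with $\det A=a$. Lemma \ref{lem:engulf}(a)
gives
\begin{equation}\label{eq:A}
|A|\le Ca^\beta,\qquad|A^{-1}|=|A|/a\le Ca^{\beta-1}.
\end{equation}
Put $\alpha=\beta/(1-\beta)$. Choosing $a=c|z|^{1/\beta}$ and using
\eqref{eq:excess} gives the lower bound in (i). If $a=Cr^{1+\alpha}$,
the box contains the $d$--ball of radius $r$ about $p$. On that ball
$u$ is within $Cr^{1+\alpha}$ of an affine function, whose
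$t$--derivative is at most $C\log(1/r)$. Since
$r^2\log(1/r)\le Cr^{1+\alpha}$, the function $u$ is within
$Cr^{1+\alpha}$ of an affine function of $z$ alone. This gives the
upper bound in (i). Comparing these approximations on overlapping balls
gives the existence and H\"older continuity of $\nabla u$.

For (iii) we adapt the covering argument of De Philippis, Figalli and
Savin \cite{DFS}. By Lemma \ref{lem:approx} it suffices to bound
$\cH(u)$ in $L^{1+\e}$ for regular $u$. For an adapted $A$, put
$e(A)=|A|^2/\det A$. The rescaled function $U$ satisfies
$\int_{Q_{1/2}}|\cH(U)|\le C$, and $\det\cH(U)\ge1$ a.e. So
$C^{-1}I\le\cH(U)\le CI$ on at least half of $Q_\sigma$. Scaling back,
we get
\begin{equation}\label{eq:good}
\int_{p\,\delta_AQ_{1/2}}|\cH(u)|\le C\int_{\mathcal G}|\cH(u)|,\qquad
\mathcal G=p\,\delta_AQ_\sigma\cap
\{C^{-1}e(A)\le|\cH(u)|\le Ce(A)\}.
\end{equation}
At a point $p$ where the semiconcave function $u$ is twice
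differentiable, we have $|\cH(u)(p)|\le Ce(A)$ for all adapted $A$ of
small determinant. Also $e(\sqrt{a_0}\,I)=1$, and by Lemma
\ref{lem:engulf}(a), $e(A)$ changes by a bounded factor when the
determinant is halved.

Fix $M$ large and a small $d$--ball $B_r\Subset\Omega''$. Put
\[
r_k=r+C_*M^{-k\beta},\qquad\mathcal E_k=B_{r_k}\cap\{|\cH(u)|\ge M^k\},
\]
and let $k$ be large. For a.e.\ $p\in\mathcal E_{k+1}$ we can choose an
adapted $A$ with $e(A)$ comparable to $M^k$, and such that
$M^k\le|\cH(u)|<M^{k+1}$ on $\mathcal G$. Since $e(A)\le C/\det A$,
\eqref{eq:A} gives $|A|\le CM^{-k\beta}$. So the box lies in $B_{r_k}$
if $C_*$ is large, and
$\mathcal G\subset\mathcal E_k\setminus\mathcal E_{k+1}$.

By Lemma \ref{lem:engulf}(b) and Vitali's argument, there is a family
of these boxes such that the sets $p\,\delta_AQ_\sigma$ are disjoint
and the sets $p\,\delta_AQ_{1/2}$ cover almost all of
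$\mathcal E_{k+1}$. Summing \eqref{eq:good}, we obtain
\[
\int_{\mathcal E_{k+1}}|\cH(u)|\le
C\int_{\mathcal E_k\setminus\mathcal E_{k+1}}|\cH(u)| .
\]
Thus $\int_{\mathcal E_k}|\cH(u)|$ decays geometrically, and
$\cH(u)\in L^{1+\e}(B_r)$ with a uniform bound.

Finally, $X_iX_ju$ differs from $\cH(u)_{ij}$ by a multiple of $\p_tu$.
For every $\cH$--convex function,
$\|\p_tu\|_{L^2(\Omega')}\le C\osc_\Omega u$ by
\cite[Section 4]{GM2}. This proves (iii).
\end{proof}

\begin{remark}\rm
Part (ii) cannot be improved to a Lipschitz bound. The horizontal
Hessian of $t\log\|p\|$ is bounded. So for small $\kappa>0$ the
function $|z|^2+\kappa t\log\|p\|$ solves \eqref{eq:main}, with
$\Lambda=3$, and its $t$--derivative is unbounded. Functions
independent of $t$ solve the Euclidean equation. Therefore Wang's
examples \cite{W} show that $\alpha$ and $\e$ must depend on $\Lambda$.
Likewise, the singular solutions in $\R^{2n}$ of Pogorelov and
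Caffarelli \cite{C3} show that the analogue of (i) fails in $\HH^n$ for
$n\ge2$.
\end{remark}

\section{Appendix}

\begin{lemma}\label{lem:convex}
Let $V:\R^2\to[0,\infty]$ be convex and lower semicontinuous, with
$V(0)=0$. Suppose that $V$ does not vanish on any line through $0$.
Then there are a bounded cylinder $\mathcal D\ni0$ and a smooth
function $b$ such that $\cH(b)>0$ on $\bar{\mathcal D}$, $b(0)>0$, and
$b(z,t)<V(z)$ on $\p\mathcal D$.
\end{lemma}

\begin{proof}
If the domain of the Legendre transform of $V$ had empty interior, $V$
would be affine, and hence zero, on a line through $0$. So
$V(z)-\xi\cdot z\ge c|z|-C$ for some $\xi$. Choose $R$ with
$cR-C\ge2$, and put
\[
b=\xi\cdot z+\tfrac12+|z|^2/R^2-t^2/R^4 .
\]
Since $\cH(t^2)=2\nabla t\otimes\nabla t$ and $|\nabla t|=|z|/2$, we
have $\cH(b)>0$ for $|z|\le R$. Take $\mathcal D=\{|z|<R,\ |t|<T\}$
with $T$ large.
\end{proof}

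\begin{lemma}\label{lem:line}
Let $\pi\not\equiv0$ be an affine function that vanishes on the
$x$--axis. Let $I$ be a compact segment of that axis. If $\{\pi=0\}$
has a center, assume that it is not in $I$. Then there is a smooth
$\cH$--convex function $b_0$ on a neighborhood of $I\times\R^2$ such
that $b_0=0$ on $I$ and
\[
b_0\le C\pi^2-(y^2+t^2).
\]
\end{lemma}

\begin{proof}
Suppose first that $\pi$ is a multiple of $y$. Let
$\chi(x)=1/(R^2-x^2)$ with $R$ large. Since $\chi\chi''>2\chi'^2$, we
have $\cH(y^2\chi)e\cdot e\ge c\,(y^2e_1^2+e_2^2)$ near $I$. Also
$\cH(t^2)e\cdot e=\frac12(xe_2-ye_1)^2$. So $\tilde b=Ay^2\chi(x)-t^2$
is $\cH$--convex for large $A$, and it has the required properties.

Otherwise, translate the center to the origin, so that $\pi$ is a
multiple of $t$. After a rotation, $I\subset\{x>0\}$. The projective
map
\[
\Phi(x,y,t)=\Big(\frac1x,\,-\frac{2t}x,\,-\frac y{2x}\Big)
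\]
preserves the relation $t'-t=\frac12\omega(z,z')$, so it maps
horizontal segments to horizontal segments. Take $\tilde b$ for the
segment $\Phi(I)$. Then $x\cdot(\tilde b\circ\Phi)$ is convex on
horizontal segments, and it is at most $Ct^2-cy^2$. A multiple of it is
the required function.
\end{proof}

\begin{lemma}\label{lem:plane}
Let $\lambda,k>0$. There is a $\lambda$--subsolution of the form
$kt^2+\psi(|z|)$ with
\[
0\le\psi(r)\le(3\lambda)^{3/2}k^{-1/2}\,r .
\]
Consequently, for every plane $\Pi$ there are nonnegative
$\lambda$--subsolutions that are arbitrarily small on any given bounded
subset of $\Pi$.
\end{lemma}

\begin{proof}
Put $s^2=3\lambda/k$ and $A=3\lambda s$. Define $\psi$ by $\psi(0)=0$
and $\psi'(r)=Ar/(r+s)$. The eigenvalues of $\cH(kt^2+\psi)$ are
\[
\psi''=\frac{As}{(r+s)^2}\qquad\text{and}\qquad
\frac{\psi'}r+\frac{kr^2}2=\frac A{r+s}+\frac{kr^2}2 .
\]
Their product is at least $A^2/(8s^2)$ for $r\le s$, and at least
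$Ask/8$ for $r\ge s$. Both numbers equal $9\lambda^2/8$. Translating,
and letting $k\to\infty$, proves the last assertion for nonvertical
planes. For the plane $\{y=0\}$, use $ky^2+\lambda^2x^2/(4k)$.
\end{proof}

\end{document}
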